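\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\spinc}{\mathrm{spin}^c}
\newcommand{\wt}{\widetilde}
\newcommand{\Dbl}{\mathsf{D}}
\newcommand{\red}{/\!\!/}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PD}{PD}

\title[Direct summands of $\widetilde H$-cobordism groups]{Direct summands of $\widetilde H$-cobordism groups,\\ linking forms, and real Fr{\o}yshov invariants}
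\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kang, Park, and Taniguchi recently found an infinite cyclic subgroup in the kernel of the map from Kawauchi's smooth $\wt H$-cobordism group to the topological one. We prove that this kernel contains a copy of $\Z^\infty\oplus\Z_2^\infty$ which is a direct summand of the whole smooth group. The result holds over every coefficient field, and the summand is generated by zero-surgeries on topologically slice knots. As a consequence, we prove the conjecture of Hedden, Kim, and Livingston that the concordance group of topologically slice knots has a $\Z_2^\infty$ summand. The main tool is a cancellation theorem for Blanchfield forms decorated with the real Fr{\o}yshov invariants of cyclic branched covers.
\end{abstract}

\maketitle

\section{Introduction}

The subgroup $\mathcal T$ of topologically slice knots in the smooth concordance group $\mathcal C$ is a standard measure of the gap between smooth and topological $4$-manifolds. It has a $\Z^\infty$ direct summand \cite{Hom15,OSS17,DHST21} and a $\Z_2^\infty$ subgroup \cite{HKL16}. We show that both phenomena survive under the much coarser relation of $\wt H$-cobordism, and that the torsion also splits off as a summand.

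Recall that a \emph{distinguished homology handle} is a pair $(Y,\phi)$, where $Y$ is an oriented integral homology $S^1\times S^2$ and $\phi$ generates $H^1(Y;\Z)$. Two such pairs are \emph{$\wt H$-cobordant} if the two classes extend over a compact connected oriented cobordism $W$ whose resulting infinite cyclic cover satisfies $\dim H_*(\wt W;\Q)<\infty$. Kawauchi \cite{Kaw76} made the equivalence classes into an abelian group. It is denoted by $\Omega(S^1\times S^2)$ when the cobordisms are smooth and by $\Omega^{\mathrm{top}}(S^1\times S^2)$ when they are topological. Zero-surgery and forgetting the smooth structure give homomorphisms
\[
\mathcal C\xrightarrow{\ \mathcal S\ }\Omega(S^1\times S^2)\xrightarrow{\ \iota\ }\Omega^{\mathrm{top}}(S^1\times S^2).
\]

The first nonzero elements of $\ker\iota$ are due to Kang, Park, and Taniguchi \cite{KPT26}. Using real Seiberg--Witten theory on cyclic covers of large $2$-power degree, they proved that $\Sigma(2,3,5)\#(S^1\times S^2)$ generates an infinite cyclic subgroup of the kernel. They asked whether the kernel has infinite rank, whether it contains classes other than those of $Z\#(S^1\times S^2)$ for homology spheres $Z$, and whether it contains torsion \cite[Questions~1.5 and~1.6]{KPT26}. Our main theorem answers all three questions affirmatively.

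\begin{thm}\label{thm:main}
The group $\Omega(S^1\times S^2)$ has a direct summand isomorphic to $\Z^\infty\oplus\Z_2^\infty$ which is contained in $\ker\iota$. This summand is generated by zero-surgeries on topologically slice knots in $S^3$. It has a complement containing every homology handle with trivial Alexander polynomial, and in particular every $Z\#(S^1\times S^2)$ with $Z$ a homology sphere.
\end{thm}

Replacing $\Q$ by a field $F$ in the definition gives groups $\Omega_F(S^1\times S^2)$ and $\Omega_F^{\mathrm{top}}(S^1\times S^2)$, together with maps $\mathcal S_F$ and $\iota_F$. It is shown in \cite{KPT26} that $\ker\iota_F$ always contains $\Z$, and that it contains $\Z^\infty$ when $F=\F_2$. The second result uses spin structures on the covers of a cobordism, which need not exist in other characteristics. Our argument does not depend on the field.

\begin{cor}\label{cor:fields}
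For every field $F$, Theorem~\ref{thm:main} holds with $\Omega_F(S^1\times S^2)$ and $\iota_F$ in place of $\Omega(S^1\times S^2)$ and $\iota$.
\end{cor}

When Hedden, Kim, and Livingston constructed a $\Z_2^\infty$ subgroup of $\mathcal T$, they conjectured that $\mathcal T$ has a $\Z_2^\infty$ summand \cite[Section~1]{HKL16}. To our knowledge this conjecture has remained open. Composing our invariants with $\mathcal S$ proves it.

\begin{cor}\label{cor:knots}
There is a subgroup $\Z^\infty\oplus\Z_2^\infty\subset\mathcal T$ which is a direct summand of $\mathcal C$, and hence of $\mathcal T$.
\end{cor}

We now describe the proof. The Fr{\o}yshov-type homomorphism of \cite{KPT26} takes values in the group of rational sequences modulo finitely supported ones. That group is divisible, so a different kind of invariant is needed to split off a summand. We keep the idea, introduced in \cite{KPT26}, of passing to high $2$-power covers, but we use all real $\spinc$ structures on them. The real Fr{\o}yshov invariants of Konno--Miyazawa--Taniguchi \cite{KMT24} then become functions on finite quotients of the Alexander module. We call the Blanchfield form together with these functions a \emph{decorated form}. If a homology handle is smoothly null-cobordant, the normalized functions vanish on a metabolizer. Obstructions of this shape go back to Casson and Gordon \cite{CG78}, and were developed for correction terms in \cite{JN07,GRS08,HLR12}.

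The new step is to turn this obstruction into homomorphisms. As in classical Witt theory \cite{QSS79}, a decorated form has a unique reduced representative. The classical theory has many relations among anisotropic forms, but the decoration makes the situation rigid, because a rational-valued polynomial function on a finite abelian group is constant. We deduce that the signed number of copies of a given simple, nontrivially decorated form in the reduced representative is additive (Theorem~\ref{thm:mult}). This gives homomorphisms from $\Omega(S^1\times S^2)$ to $\Z$ and to $\Z_2$ (Theorem~\ref{thm:hom}).

It remains to find topologically concordant knots whose decorated forms are simple and different. We use the genus one knots of \cite{HKL16} and a variant with unequal twisting. We do not compute their real Fr{\o}yshov invariants. Instead, we use definite cobordisms to estimate the difference between the largest and the smallest of them in every high cover (Proposition~\ref{prop:osc}).

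Our homomorphisms vanish when the Alexander polynomial is trivial, and we do not address the surjectivity of $\mathcal S_F$ raised in \cite[Question~1.7]{KPT26}. We also leave the following questions open.

\begin{ques}
Do the classes of $Z\#(S^1\times S^2)$, for homology spheres $Z$, generate a subgroup of infinite rank in $\Omega(S^1\times S^2)$?
\end{ques}

\begin{ques}
Does $\ker\iota$ contain an element of finite order greater than two?
\end{ques}

\subsection*{Notation}
We write $\Z_2=\Z/2\Z$, and the exponent $\infty$ denotes a countably infinite direct sum. The ring $\Lambda=\Q[t^{\pm1}]$ carries the involution $\bar t=t^{-1}$. If an involution acts on a group $H$, then $H^-$ is the subgroup on which it acts by $-1$. The reversed mirror image of a knot $K$ is $-K$, and $U$ is the unknot. Floer theories have coefficients in $\F_2$.

\section{Decorated linking forms and cancellation}\label{sec:algebra}

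This section is purely algebraic. A \emph{module} means a $\Lambda$-module of finite dimension over $\Q$.

\subsection{Finite quotients of a module}

Set $R=\Z[\frac12][t^{\pm1}]$ and $q_n=t^{2^n}+1$. A \emph{lattice} in a module $A$ is a finitely generated $R$-submodule $A^\circ$ which spans $A$ over $\Q$. We put
\[
A_n\coloneqq A^\circ/q_nA^\circ .
\]

\begin{lem}\label{lem:levels}
For all sufficiently large $n$, the group $A_n$ is finite, and the groups obtained from two given lattices are canonically isomorphic. A homomorphism $A\to B$ induces homomorphisms $A_n\to B_n$ for large $n$, compatibly with sums and composition. A short exact sequence of modules induces short exact sequences for large $n$.
\end{lem}

\begin{proof}
Let $A'\subset A^\circ$ be lattices. The finitely generated $R$-module $A^\circ/A'$ is annihilated by an odd integer and by a primitive integer polynomial, so it is finite. Each of its composition factors is a finite field of odd characteristic. In such a field, $q_n=0$ forces $t$ to have order exactly $2^{n+1}$, which happens for at most one $n$. Thus $q_n$ acts invertibly on $A^\circ/A'$ for large $n$, and the snake lemma gives $A'/q_nA'\cong A^\circ/q_nA^\circ$. Two arbitrary lattices are compared through their intersection. For $g\colon A\to B$, we define $A_n\to B_n$ using lattices with $g(A^\circ)\subset B^\circ$.

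The $q_n$ are distinct irreducible polynomials, so they act invertibly on any given module for large $n$. Then $q_nA^\circ$ is a lattice, and $A_n$ is finite. Finally, given an exact sequence $0\to A\to B\to C\to0$, choose a lattice in $B$, and take its intersection with $A$ and its image in $C$. Since $q_n$ is injective on $C$, the snake lemma proves the last assertion.
\end{proof}

For the rest of this section, every assertion involving $n$ is understood to hold for all $n\geq n_0$. The bound $n_0$ may depend on the finitely many modules, maps, and decorations under discussion, but not on elements of the groups $A_n$. For a submodule $B\subset A$, we regard $B_n$ as a subgroup of $A_n$.

\subsection{Reduction and cancellation}

A \emph{linking form} on $A$ is a nonsingular Hermitian pairing $\lambda\colon A\times A\to\Q(t)/\Lambda$. Submodules satisfy $B^{\perp\perp}=B$, $(B\cap C)^\perp=B^\perp+C^\perp$, and $\dim B+\dim B^\perp=\dim A$.

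\begin{defn}
A \emph{decorated form} is a triple $X=(A,\lambda,f)$, where $\lambda$ is a linking form on a module $A$ and $f$ is a sequence of functions $f_n\colon A_n\to\Q$ with $f_n(0)=0$. Sequences which agree for large $n$ are identified. An \emph{isomorphism} of decorated forms is a $\Lambda$-linear isometry which preserves $f$. We set $-X=(A,-\lambda,-f)$, and we decorate the orthogonal sum $X\oplus X'$ by $(x,x')\mapsto f_n(x)+f'_n(x')$.

A submodule $B\subset A$ is a \emph{summand} of $X$ if $A=B\oplus B^\perp$ and $f_n(y+z)=f_n(y)+f_n(z)$ for all $y\in B_n$ and $z\in(B^\perp)_n$. A summand is itself a decorated form by restriction.
\end{defn}

The functions $f_n$ are otherwise arbitrary; in particular, they are not assumed to be related to $\lambda$.

\begin{defn}
A submodule $L\subset A$ is \emph{admissible} if $L\subset L^\perp$ and
\[
f_n(x+l)=f_n(x)\qquad\text{for all }x\in(L^\perp)_n,\ l\in L_n.
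\]
In this case $\lambda$ and $f$ descend to $L^\perp/L$. The resulting decorated form $X\red L$ is called a \emph{reduction} of $X$. We say that $X$ is \emph{reduced} if it has no nonzero admissible submodule. We say that $X$ is \emph{metabolic} if $0$ is a reduction of $X$, that is, if $f_n$ vanishes on $L_n$ for some $L=L^\perp$.
\end{defn}

If $L$ is admissible in $X$ and $L'/L$ is admissible in $X\red L$, then $L'$ is admissible in $X$. Thus a reduction of a reduction is a reduction, and every decorated form has a reduction which is reduced.

For a function $g$ on an abelian group, write $\partial_yg(x)=g(x+y)-g(x)$. These difference operators commute with one another.

\begin{lem}\label{lem:diff}
Let $H$ be a finite abelian group, $g\colon H\to\Q$ a function, and $y\in H$. If $\partial_y^jg=0$ for some $j\geq1$, then $\partial_yg=0$.
\end{lem}

\begin{proof}
For each $x$, the function $i\mapsto g(x+iy)$ on $\Z$ is both polynomial and periodic.
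\end{proof}

The next proposition says that a sum of two reduced forms can only be reduced by cancelling a summand against its negative.

\begin{prop}\label{prop:cancel}
Let $X$ and $X'$ be reduced, and let $L$ be admissible in $X\oplus X'$. Then there are decorated forms $X_0,X_1,X_1'$ such that
\[
X\cong X_0\oplus X_1,\qquad X'\cong(-X_0)\oplus X_1',\qquad (X\oplus X')\red L\cong X_1\oplus X_1'.
\]
\end{prop}

\begin{proof}
Let $\pi,\pi'$ be the projections of $A\oplus A'$ to its factors. Admissibility says that
\begin{equation}\label{eq:adm}
\partial_yf_n(x)=-\partial_{y'}f'_n(x')\qquad\text{for all }(x,x')\in(L^\perp)_n,\ (y,y')\in L_n.
\end{equation}
The orthogonal complement of $\pi(L^\perp)$ in $A$ is $L\cap A$. Taking $y'=0$ in \eqref{eq:adm} therefore shows that $L\cap A$ is admissible in $X$. Hence $L\cap A=0$ and $\pi(L^\perp)=A$. The same holds for $A'$. It follows that $L$ is the graph of an isomorphism $g$ from $B\coloneqq\pi(L)$ to $B'\coloneqq\pi'(L)$, which carries $\lambda$ to $-\lambda'$.

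Let $x\in A_n$, $y\in B_n$, and $z\in(B^\perp)_n$. Choose $x'$ with $(x,x')\in(L^\perp)_n$. Since $B^\perp\oplus0\subset L^\perp$, we also have $(x+z,x')\in(L^\perp)_n$. Applying \eqref{eq:adm} to both pairs gives
\begin{equation}\label{eq:mixed}
\partial_z\partial_yf_n=0\quad\text{on }A_n.
\end{equation}
In particular, $\partial_y^2f_n=0$ for $y\in(B\cap B^\perp)_n$. By Lemma~\ref{lem:diff}, the submodule $B\cap B^\perp$ is admissible in $X$, so it is zero. Thus $A=B\oplus B^\perp$, and evaluating \eqref{eq:mixed} at $0$ shows that $B$ is a summand of $X$. Likewise $B'$ is a summand of $X'$.

Setting $x=x'=0$ in \eqref{eq:adm} gives $f'_n(gy)=-f_n(y)$, so $B'\cong-B$ as decorated forms. Finally, $L^\perp=L\oplus B^\perp\oplus B'^\perp$. We may therefore take $X_0=B$, $X_1=B^\perp$, and $X_1'=B'^\perp$.
\end{proof}

\begin{lem}\label{lem:unique}
Any two reduced reductions of a decorated form $X$ are isomorphic.
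\end{lem}

\begin{proof}
Let $X_i=X\red L_i$ be reduced for $i=1,2$. Let $C$ be the image of $L_1^\perp\cap L_2^\perp$ under the diagonal map to $L_1^\perp/L_1\oplus L_2^\perp/L_2$. In $X_1\oplus(-X_2)$, the submodule $C$ is isotropic and the decoration vanishes on $C_n$. If $([y_1],[y_2])\in C^\perp$, then $y_1-y_2\in(L_1^\perp\cap L_2^\perp)^\perp=L_1+L_2$. Write $y_1-y_2=l_1+l_2$ with $l_i\in L_i$. The element $y_1-l_1=y_2+l_2$ lies in $L_1^\perp\cap L_2^\perp$ and maps to $([y_1],[y_2])$. Hence $C=C^\perp$, so $X_1\oplus(-X_2)$ is metabolic. Proposition~\ref{prop:cancel} now gives $X_1\cong X_2$.
\end{proof}

We denote this reduced form by $X^{\mathrm{red}}$.

\subsection{Multiplicities}

An \emph{atom} is a decorated form whose module is simple and whose decoration is nonzero, meaning that $f_n\neq0$ for infinitely many $n$.

\begin{lem}\label{lem:atom}
Let $T$ and $B$ be summands of a decorated form $X$, and suppose that $T$ is an atom. Then $T\subset B$ or $T\subset B^\perp$.
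\end{lem}

\begin{proof}
Suppose not, and let $\pi\colon A\to T$ be the orthogonal projection. Neither $B^\perp$ nor $B$ is contained in $\ker\pi=T^\perp$. Since $T$ is simple, $\pi(B)=\pi(B^\perp)=T$. Given $x\in T_n$, choose $y\in B_n$ and $z\in(B^\perp)_n$ with $\pi y=\pi z=x$, and let $g$ be the restriction of $f_n$ to $T_n$. As $B$ is a summand, $\partial_y\partial_zf_n=0$. As $T$ is a summand, $\partial_xf_n=(\partial_xg)\circ\pi$. Therefore
\[
0=\partial_y\partial_z\partial_xf_n=(\partial_x^3g)\circ\pi .
\]
Lemma~\ref{lem:diff} gives $g(x)=g(0)=0$. So the decoration of $T$ is zero, a contradiction.
\end{proof}

For an atom $S$, let $c_S(X)$ be the number of submodules of $A$ which are summands of $X$ isomorphic to $S$. By Lemma~\ref{lem:atom}, any two of them are equal or orthogonal, so $c_S(X)$ is finite. The same lemma shows that such a summand of $X\oplus X'$ lies in $A$ or in $A'$. A submodule of $A$ is a summand of $X\oplus X'$ if and only if it is a summand of $X$, so
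\begin{equation}\label{eq:count}
c_S(X\oplus X')=c_S(X)+c_S(X').
\end{equation}

\begin{defn}
The \emph{multiplicity} of an atom $S$ in $X$ is
\[
\mu_S(X)\coloneqq
\begin{cases}
c_S(X^{\mathrm{red}})-c_{-S}(X^{\mathrm{red}})\in\Z&\text{if }S\not\cong-S,\\
c_S(X^{\mathrm{red}})\bmod2\ \in\Z_2&\text{if }S\cong-S.
\end{cases}
\]
We write $\Gamma_S$ for the target group, which is $\Z$ or $\Z_2$ accordingly.
\end{defn}

\begin{thm}\label{thm:mult}
For every atom $S$, the following hold.
\begin{enumerate}
\item $\mu_S(X\oplus X')=\mu_S(X)+\mu_S(X')$.
\item $\mu_S(X)=0$ if $X$ is metabolic, or if the module of $S$ is not a composition factor of the module of $X$.
\item $\mu_S(S)=1$. If the module of $X$ is simple and $X\not\cong\pm S$, then $\mu_S(X)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $c$ denote $c_S-c_{-S}$ or $c_S\bmod2$, so that $\mu_S(X)=c(X^{\mathrm{red}})$. By \eqref{eq:count}, $c$ is additive, and by definition $c(-X)=-c(X)$. The form $X^{\mathrm{red}}\oplus X'^{\,\mathrm{red}}$ is a reduction of $X\oplus X'$. Thus Lemma~\ref{lem:unique} and Proposition~\ref{prop:cancel} give
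\[
X^{\mathrm{red}}\cong X_0\oplus X_1,\qquad X'^{\,\mathrm{red}}\cong(-X_0)\oplus X_1',\qquad(X\oplus X')^{\mathrm{red}}\cong X_1\oplus X_1'.
\]
Applying $c$ proves (1). For (2), the module of $X^{\mathrm{red}}$ is a subquotient of that of $X$, and it is zero if $X$ is metabolic. For (3), every decorated form on a simple module is reduced.
\end{proof}

\section{Real Fr{\o}yshov invariants and definite cobordisms}\label{sec:real}

We collect the input from real Seiberg--Witten theory and derive the inequalities used in our computations.

\subsection{The real Fr{\o}yshov inequality}

An orientation-preserving smooth involution $\tau$ of a $3$- or $4$-manifold is \emph{odd} if its fixed set is nonempty and has codimension two. A $\spinc$ structure $\s$ is \emph{real} if $\tau^*\s\cong\bar\s$. If $\tau$ is odd and $b_1=0$, then a real $\s$ carries a \emph{real structure}, that is, an antilinear isometric involution $I$ of the spinor bundle which covers $\tau$ and is compatible with Clifford multiplication \cite[Section~2]{KMT24}. If $\s$ is real, then $c_1(\s)$ is anti-invariant, and $\s+\xi$ is real for every anti-invariant class $\xi\in H^2$.

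Let $M$ be a rational homology $3$-sphere with an odd involution, and let $\s$ be real. Konno, Miyazawa, and Taniguchi define a $\Z_2$-spectrum $SWF_R(M,\s)$ by taking the part of Manolescu's construction \cite{Man03} fixed by $\mathcal I(a,\Phi)=(-\tau^*a,I\Phi)$. Its reduced Borel cohomology is a module over $H^*(B\Z_2)=\F_2[w]$. The \emph{real Fr{\o}yshov invariant} $\delta_R(M,\s)\in\Q$ is half the least degree of a class which is not $w$-torsion.

\begin{thm}[{\cite[Section~3]{KMT24}}]\label{thm:KMT}
The invariant $\delta_R$ has the following properties.
\begin{enumerate}
\item It changes sign under orientation reversal, is additive under equivariant connected sum at fixed points, and vanishes for $S^3$ with the standard rotation.
\item Let $V$ be a connected smooth cobordism from $M$ to $M'$ with $b_1(V)=0$, equipped with an odd involution extending those of $M$ and $M'$. If the intersection form is negative definite on $H_2(V;\Q)^-$, then every real $\spinc$ structure $\s$ on $V$ satisfies
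\[
\delta_R(M,\s|_M)+\frac{c_1(\s)^2-\sigma(V)}{16}\leq\delta_R(M',\s|_{M'}).
\]
\end{enumerate}
\end{thm}

For a rational homology sphere $N$, let $\Dbl N\cong N\#N$ be the double cover of $N$ branched over an unknot in a ball. Its involution exchanges the summands, and its real $\spinc$ structures are the $\tk\#\bar\tk$ for $\tk$ a $\spinc$ structure on $N$. For integral homology spheres, the following formula is contained in \cite[Section~5.4]{KPT26}. We need it for all $\tk$.

\begin{lem}\label{lem:double}
We have $\delta_R(\Dbl N,\tk\#\bar\tk)=\frac12d(N,\tk)$, where $d$ is the Heegaard Floer correction term.
\end{lem}

\begin{proof}
Join two copies of $N\times[0,1]$ by a $1$-handle to obtain $V$ with $\partial V=\Dbl N\sqcup-N\sqcup-N$. The exchange of the two copies extends to an odd involution of $V$. Give $V$ the real $\spinc$ structure restricting to $\tk$ and $\bar\tk$ on the two copies, and choose a real structure, an invariant metric, and an invariant reference connection.

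Khandhawit's construction of the relative Bauer--Furuta map \cite{Kha15} allows disconnected boundary. It uses the slice defined by $d^*a=0$, $d^*(a|_{\partial V})=0$, and $\int_C*a=0$ for every boundary component $C$. The involution $\mathcal I$ preserves this slice and commutes with the Seiberg--Witten map, boundary restriction, and the spectral projections. As in \cite[Section~3]{KMT24}, we may therefore choose the finite-dimensional approximation invariantly and restrict it to the $\mathcal I$-fixed parts. Since $\mathcal I$ exchanges the Coulomb slices of the two copies of $-N$, the fixed part of their product projects isomorphically to the first slice. This identifies its flow with the ordinary Seiberg--Witten flow of $(-N,\tk)$, with $\Z_2$ acting as $\{\pm1\}\subset S^1$.

The real index of the Dirac operator on fixed spinors equals its complex index on all spinors. Since $b_2(V)=0$, this is $\mathbf n(\Dbl N)+2\mathbf n(-N)$, where $\mathbf n$ is the metric correction term of \cite{Man03}. It cancels the corrections in the definitions of $SWF_R(\Dbl N)$ and $SWF(-N)$, which are $\mathbf n(\Dbl N)$ real dimensions and $\mathbf n(-N)$ complex dimensions. On $1$-forms, the linearized operator with its boundary condition is an isomorphism because $b_1(V)=b^+(V)=0$. Hence it is an isomorphism on the anti-invariant forms. We obtain a stable $\Z_2$-map
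\[
S^0\longrightarrow SWF_R(\Dbl N,\tk\#\bar\tk)\wedge SWF(-N,\tk)
\]
which is an equivalence on $\Z_2$-fixed sets.

By the localization theorem, the target has no nontorsion class of negative degree. By the K\"unneth theorem over $\F_2[w]$, the least degree of a nontorsion class is additive under smash products. For an $S^1$-spectrum, $\Z_2$-Borel cohomology is obtained from $S^1$-Borel cohomology by the extension of scalars $\F_2[w^2]\subset\F_2[w]$, so the least degree is the same in both theories. For $SWF(-N,\tk)$ it equals $d(-N,\tk)=-d(N,\tk)$, by the graded identification of Seiberg--Witten and Heegaard Floer homology; see \cite{LM18,KLT20,Cri13,Ram18}. Thus $2\delta_R(\Dbl N,\tk\#\bar\tk)\geq d(N,\tk)$. Replacing $N$ by $-N$ gives the opposite inequality.
\end{proof}

\subsection{Extreme values under handle attachment}

Let $\delta_{\min}(M)$ and $\delta_{\max}(M)$ be the smallest and largest values of $\delta_R(M,\s)$ over real $\s$, and set
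\[
\osc(M)\coloneqq\delta_{\max}(M)-\delta_{\min}(M).
\]
We control these numbers by finding short characteristic covectors. For the use of such covectors with ordinary correction terms, see \cite{OS12}.

\begin{lem}\label{lem:handles}
Let $M$ be a rational homology sphere with an odd involution $\tau$, admitting a real $\spinc$ structure. Let $V$ be a negative definite cobordism from $M$ to $M'$, obtained by equivariantly attaching $r$ pairs of $2$-handles, with the two handles of each pair exchanged by $\tau$. Denote the classes of their cores by $h_i,\tau h_i\in H_2(V,M)\subset H_2(V;\Q)$, and define an $r\times r$ matrix by
\[
G_{ij}=-\tfrac12(h_i-\tau h_i)\cdot(h_j-\tau h_j).
\]
Then
\[
\delta_{\min}(M')\geq\delta_{\min}(M)+\frac{r-\tr G}8,\qquad
\delta_{\max}(M')\geq\delta_{\max}(M)+\frac{r-\tr G^{-1}}8.
\]
\end{lem}

\begin{proof}
A real $\spinc$ structure on either end extends to a real $\spinc$ structure on $V$. Indeed, $V$ is built from that end by attaching pairs of $2$-handles. We extend over one handle of each pair and use the real structure to transport the conjugate extension to the other.

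Fix a real $\spinc$ structure on $M'$ and such an extension $\s$. Rationally, $\PD c_1(\s)=\sum x_i(h_i-\tau h_i)$ for some $x\in\Q^r$. Since $\sigma(V)=-2r$, we have
\[
\frac{c_1(\s)^2-\sigma(V)}{16}=\frac{r-x^TGx}8.
\]
Adding $\PD(h_i-\tau h_i)$ to $\s$ keeps it real, does not change its restriction to $M'$, and increases $x_i$ by $2$. Choose $y_i\in x_i+2\Z$ independently at random, where $y_i$ has mean zero and is supported on two consecutive points of this coset. Each $y_i$ has variance at most $1$, so the expectation of $y^TGy$ is at most $\tr G$. Hence some extension has $x^TGx\leq\tr G$, and Theorem~\ref{thm:KMT} gives the first inequality.

For the second, fix a real $\spinc$ structure on $M$ attaining $\delta_{\max}(M)$, and modify its extension using the cocores instead of the cores. This preserves the restriction to $M$. The cocores form the dual basis to the cores, so the same argument applies with $G^{-1}$ in place of $G$.
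\end{proof}

\section{Additive $\wt H$-cobordism invariants from decorated forms}\label{sec:invariants}

We associate a decorated form to each knot in a homology sphere and show that its multiplicities depend only on the $\wt H$-cobordism class of the zero-surgery.

\subsection{The decorated Blanchfield form}

Let $K$ be an oriented knot in an oriented integral homology sphere $Z$. Its integral Alexander module $\mathcal A$ is $\Z$-torsion-free, so $\mathcal A[\frac12]$ is a lattice in $A=\mathcal A\otimes\Q$. Let $\lambda$ be the Blanchfield form on $A$. For $m=2^n$, let $M_n(K)$ be the $2m$-fold cyclic cover of $Z$ branched over $K$, with the odd involution $\tau=t^m$.

The group $H_1(M_n(K))\cong\mathcal A/(t^{2m}-1)\mathcal A$ is finite of odd order. It therefore splits into the eigenspaces of $\tau$, and projection gives an isomorphism
\[
H_1(M_n(K))^-\cong\mathcal A/(t^m+1)\mathcal A=A_n.
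\]
Let $\s_0$ be the unique $\spinc$ structure on $M_n(K)$ with $c_1=0$. The real $\spinc$ structures are exactly the $\s_x=\s_0+\PD(x)$ for $x\in A_n$.

\begin{defn}
The \emph{decorated Blanchfield form} of $K$ is $X(K)=(A,\lambda,f)$, where
\[
f_n(x)=\delta_R(M_n(K),\s_x)-\delta_R(M_n(K),\s_0).
\]
\end{defn}

For a connected sum of pairs, $M_n(K\#K')$ is the equivariant connected sum of $M_n(K)$ and $M_n(K')$. Theorem~\ref{thm:KMT}(1) gives
\begin{equation}\label{eq:sum}
X(K\#K')\cong X(K)\oplus X(K').
\end{equation}
Moreover, $\max f_n-\min f_n=\osc(M_n(K))$. Consequently,
\begin{equation}\label{eq:osc}
X(K)\cong\pm X(K')\quad\Longrightarrow\quad\osc(M_n(K))=\osc(M_n(K'))\text{ for all large }n.
\end{equation}

\subsection{Invariance under $\wt H$-cobordism}

\begin{prop}\label{prop:metabolic}
If the zero-surgery $Y=Z_0(K)$ is trivial in $\Omega(S^1\times S^2)$, then $X(K)$ is metabolic.
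\end{prop}

\begin{proof}
Cap off an $\wt H$-cobordism with $S^1\times B^3$. This gives a compact connected oriented smooth manifold $W$ with $\partial W=Y$, over which the distinguished class extends, such that $H_*(W;\Lambda)$ is torsion. By duality $H_*(W,Y;\Lambda)$ is also torsion. We identify $\mathcal A$ with $H_1(\wt Y;\Z)$.

\smallskip\noindent\emph{Step 1: the metabolizer.}
Consider the exact sequence
\[
H_2(W,Y;\Lambda)\xrightarrow{\ \partial\ }A\xrightarrow{\ i\ }H_1(W;\Lambda),
\]
and put $P=\ker i$. The Blanchfield pairing $\lambda_W$ between the two outer modules is nonsingular, and $\lambda(\partial z,y)=\pm\lambda_W(z,iy)$. Hence $P^\perp=(\operatorname{im}\partial)^\perp=\ker i=P$. We will show that $f_n$ vanishes on $P_n$ for all large $n$.

\smallskip\noindent\emph{Step 2: a filling of the branched cover.}
Let $W^j$ denote the $j$-fold cyclic cover of $W$. Take $m=2^n$ so large that $t^m+1$ acts invertibly on $H_*(W;\Lambda)$. For the involution $\tau=t^m$ of $W^{2m}$, we then have
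\[
H_*(W^{2m};\Q)^-\cong H_*(W;\Lambda/(t^m+1))=0.
\]
Let $\phi_m\in H^1(W^m;\Z)$ be the primitive class defining $\wt W\to W^m$. Choose disjoint embedded interior loops $\gamma_j\subset W^m$ which span $H_1(W^m;\Q)$ and satisfy $\phi_m(\gamma_j)=1$. A tubular neighborhood of $\gamma_j$ lifts to a copy of $S^1\times D^3$ in $W^{2m}$, on which $\tau(z,x)=(-z,x)$. Replace it by $D^2\times S^2$. Similarly, the surgery solid torus of $Y$ lifts to a copy of $S^1\times D^2$ in $\partial W^{2m}$, with $S^1\times\{\mathrm{pt}\}$ covering a meridian of $K$. Attach $D^2\times D^2$ along it. Extend $\tau$ over all the new pieces by $(z,x)\mapsto(-z,x)$.

The result is a connected manifold $V$ with an odd involution and $\partial V=M_n(K)$. The involution acts trivially on the homology of each piece removed or added, and on that of each gluing region. The Mayer--Vietoris sequence therefore gives $H_*(V;\Q)^-=0$. The invariant part of $H_1(V;\Q)$ is $H_1(V/\tau;\Q)$, which vanishes by the choice of the $\gamma_j$. Thus $b_1(V)=0$.

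Every real $\spinc$ structure $\s$ on $V$ has torsion first Chern class. Remove an invariant ball around an interior fixed point, and apply Theorem~\ref{thm:KMT} with both orientations. This gives
\begin{equation}\label{eq:const}
\delta_R(M_n(K),\s|_{\partial V})=-\frac{\sigma(V)}{16}\qquad\text{for every real }\s\text{ on }V.
\end{equation}

\smallskip\noindent\emph{Step 3: extending $\spinc$ structures.}
By \cite[Proposition~3.3]{KPT26}, which rests on \cite[Proposition~3.4]{Nak13}, a double cover of a compact connected oriented smooth $4$-manifold has a $\spinc$ structure with a real structure whenever its classifying class lifts to $\Z/4\Z$ coefficients. This applies to $W^{2m}\to W^m$, which is classified by $\phi_m\bmod2$.

For a free involution, $\spinc$ structures with real structure form a torsor over the second cohomology of the quotient, with coefficients in the sign local system $\ell$; see \cite[Proposition~2.3]{Nak15} and \cite[Section~2]{MPT25}. On our gluing regions we have $H^2(S^1\times S^2;\ell)=H^2(S^1\times D^2;\ell)=0$. The structure on $W^{2m}$ can therefore be glued to the real structures on the spin structures of $D^2\times S^2$ and $D^2\times D^2$. So $V$ has a real $\spinc$ structure $\s$.

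Write $|H_1(M_n(K))|=2j+1$, and replace $\s$ by $\s+jc_1(\s)$. The new structure is real, and its first Chern class is divisible by $2j+1$. It therefore restricts to $\s_0$.

Now let $P^\circ=\ker(\mathcal A\to H_1(\wt W;\Z))$. Then $P^\circ[\frac12]$ is a lattice in $P$, so $P^\circ$ maps onto $P_n\subset A_n$ for large $n$. Given $x\in P_n$, choose an element of $P^\circ$ mapping to $x/2$, and let $y$ be its image in $H_1(M_n(K))$. The anti-invariant class corresponding to $x$ is $y-\tau y$. The class $y$ is represented by a cycle in the cover of the knot exterior which bounds in $W^{2m}$. By general position it also bounds in $V$. Thus $y=\partial z$ for some $z\in H_2(V,\partial V)$, and $\s+\PD(z-\tau z)$ is a real extension of $\s_x$.

Both $\s_0$ and $\s_x$ have real extensions, so \eqref{eq:const} gives $f_n(x)=0$.
\end{proof}

\begin{thm}\label{thm:hom}
For every atom $S$, the formula $[Z_0(K)]\mapsto\mu_S(X(K))$ defines a homomorphism
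\[
\mu_S\colon\Omega(S^1\times S^2)\longrightarrow\Gamma_S.
\]
\end{thm}

\begin{proof}
Zero-surgery takes connected sum of pairs to the group operation. Every distinguished homology handle is a zero-surgery, since surgery on a loop with $\phi=1$ yields a homology sphere; see \cite[Remark~2.15]{KPT26}. Suppose that $K$ and $K'$ give the same class, and choose $K''$ giving its inverse. By Proposition~\ref{prop:metabolic}, both $X(K\#K'')$ and $X(K'\#K'')$ are metabolic. Then \eqref{eq:sum} and Theorem~\ref{thm:mult} give
\[
\mu_S(X(K))=-\mu_S(X(K''))=\mu_S(X(K')).
\]
So the map is well-defined, and the same two results show that it is additive.
\end{proof}

\section{Computations for a family of genus one knots}\label{sec:examples}

\subsection{The knots}

Let $O\cup u\cup v$ be the Borromean rings. Fix integers $a,b\geq2$ and a reversible knot $J$. Let $\alpha$ be a meridian of $u$ with a local copy of $J$ tied in, and let $\beta$ be a meridian of $v$ with a local copy of $-J$ tied in. Give $u,v,\alpha,\beta$ the framings $0,0,a,-b$. This framed link is the split union of $\alpha\cup u$ and $\beta\cup v$, each of which is a knot with a $0$-framed meridian. Surgery on it therefore gives $S^3$. We define $K(a,b;J)\subset S^3$ to be the image of $O$. For $a=b$, these are the knots studied in \cite{HKL16}.

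In the solid torus complementary to $O$, the link $u\cup v$ is the Bing double of the core. Its lift to the infinite cyclic cover is a chain $\dots,u_i,v_i,u_{i+1},v_{i+1},\dots$ of $0$-framed unknots, in which consecutive components are joined by a single clasp. We orient them so that $\operatorname{lk}(u_i,v_i)=1$ and $\operatorname{lk}(v_i,u_{i+1})=-1$. In a finite cyclic cover, the chain closes up around the axis.

\begin{lem}\label{lem:knots}
The knots $K(a,b;J)$ have the following properties.
\begin{enumerate}
\item $-K(a,b;J)=K(b,a;J)$.
\item The rational Alexander module is $\Lambda/(\Delta_{ab})$, where $\Delta_{ab}=1+ab(2-t-t^{-1})$. It is simple if $4ab+1$ is not a square.
\item If $J$ is topologically slice, then $K(a,b;J)$ is topologically concordant to $K(a,b;U)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the usual three-circle diagram of the Borromean rings, a half-turn about an axis in the plane exchanges $u$ and $v$ and reverses $O$. In the model by three ellipses in the coordinate planes, reflection in the plane of $O$ preserves each component and fixes $O$ pointwise. The composite of these symmetries reverses the orientations of $S^3$ and $O$, and carries the framed link for $(a,b;J)$ to that for $(b,a;J)$. This proves (1).

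The Alexander module is presented by the equivariant linking matrix
\[
\begin{pmatrix}0&1-t&1&0\\1-t^{-1}&0&0&1\\1&0&a&0\\0&1&0&-b\end{pmatrix}.
\]
Its determinant is $\Delta_{ab}$, and $t\Delta_{ab}$ is a quadratic with discriminant $4ab+1\neq0$. This proves (2).

The knot $K(a,b;J)$ is obtained from $K(a,b;U)$ by two satellite operations, along meridians of $\alpha$ and $\beta$, with companions $J$ and $-J$. Satellite operations preserve topological concordance of the companions, which proves (3).
\end{proof}

Let $D$ be the untwisted positive Whitehead double of the right-handed trefoil, and let $D_j$ be the connected sum of $j$ copies of $D$. This knot is reversible. It has Alexander polynomial one, so it is topologically slice \cite{FQ90}.

\begin{lem}\label{lem:surgery}
If $p\geq4j>0$, then every $\spinc$ structure $\tk$ on $S^3_p(D_j)$ satisfies
\[
-\frac58\leq\frac12d(S^3_p(D_j),\tk)\leq\frac{p-3j-1}8.
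\]
For the unknot and any $p>0$, the largest value of $\frac12d(S^3_p(U),\tk)$ is $(p-1)/8$.
\end{lem}

\begin{proof}
By \cite[Proposition~1.6]{NW15} and conjugation symmetry, the values of $\frac12d$ on $S^3_p(J)$ are
\[
\frac{(p-2i)^2}{8p}-\frac18-V_i(J),\qquad0\leq i\leq\frac p2.
\]
As $V_i(U)=0$, the assertion about the unknot follows. The complex $CFK^\infty(D_j)$ agrees with that of the torus knot $T_{2,2j+1}$ up to an acyclic summand \cite[Proposition~6.1 and Appendix~B]{HKL16}. Hence $V_i(D_j)=\max\{0,\lceil(j-i)/2\rceil\}$. For $0\leq i\leq j$, the displayed expression equals
\[
\frac{p-4j-1}8+\frac{i^2}{2p}-\epsilon_i,\qquad\epsilon_i\in\{0,\tfrac12\}.
\]
Since $0\leq i^2/2p\leq j/8$, it lies in the stated range. For $j\leq i\leq p/2$, the expression decreases with $i$ and is at least $-\frac18$.
\end{proof}

\subsection{Oscillation in high covers}

\begin{prop}\label{prop:osc}
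Let $k\geq20$, and let $a$ and $b$ be integers in the interval $(4k,5k]$. Then, for all sufficiently large $n$,
\[
\osc\bigl(M_n(K(a,b;D_k))\bigr)<\osc\bigl(M_n(K(a,b;U))\bigr).
\]
\end{prop}

\begin{proof}
Let $m=2^n\geq4$, and let $J$ be $U$ or $D_k$.

\smallskip\noindent\emph{Step 1: a negative definite cobordism.}
Blow up the clasp between $u$ and $\alpha$. This unlinks them, lowers their framings to $-1$ and $a-1$, and introduces a $(-1)$-framed unknot $e$ which is a meridian of both. Lift the new diagram to the $2m$-fold cover of $S^3$ branched over $O$. We obtain an equivariant surgery diagram of $M_n(K(a,b;J))$ with components and framings
\[
u_i\colon-1,\qquad v_i\colon0,\qquad e_i\colon-1,\qquad\alpha_i\colon a-1,\qquad\beta_i\colon-b\qquad(i\in\Z/2m\Z).
\]
The involution $\tau$ adds $m$ to the indices.

First perform the surgeries on the $\alpha_i$, $v_i$, and $\beta_i$. The sublinks $\alpha_i$ and $v_i\cup\beta_i$ lie in disjoint balls which miss the axis and are freely permuted by $\tau$. Surgery on $v_i\cup\beta_i$ gives $S^3$. The result is thus $\Dbl N_0$, where
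\[
N_0=\mathop{\#}^{m}S^3_{a-1}(J).
\]
Attaching handles along the $u_i$ and $e_i$ gives an equivariant cobordism $W_0$ from $\Dbl N_0$ to $M_n(K(a,b;J))$. Its rational intersection form is the Schur complement, in the full linking matrix, of the block belonging to the $\alpha_i,v_i,\beta_i$. We have
$\left(\begin{smallmatrix}0&1\\1&-b\end{smallmatrix}\right)^{-1}=\left(\begin{smallmatrix}b&1\\1&0\end{smallmatrix}\right)$.
With suitable orientations of the $e_i$, the nonzero intersection numbers of the handle classes are therefore
\[
u_i^2=-(2b+1),\qquad u_i\cdot u_{i\pm1}=b,\qquad e_i^2=-\frac a{a-1},\qquad u_i\cdot e_i=1.
\]
For $\zeta^{2m}=1$, put $s=|1-\zeta|^2$. On the $\zeta$-eigenspace of the deck transformation, the negative of this form has matrix
\[
G(\zeta)=\begin{pmatrix}1+bs&-1\\-1&\frac a{a-1}\end{pmatrix},\qquad\det G(\zeta)=\frac{1+abs}{a-1}>0.
\]
Hence $W_0$ is negative definite.

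\smallskip\noindent\emph{Step 2: a lower bound for $J=U$.}
Apply Lemma~\ref{lem:handles} to $W_0$, which has $r=2m$ pairs of handles. The matrix $G$ of that lemma is unitarily equivalent to the direct sum of the $G(\zeta)$ with $\zeta^m=-1$. We have
\[
\tr G(\zeta)^{-1}=\frac{2a-1+(a-1)bs}{1+abs}\leq1+\frac{2a}{1+abs}.
\]
As $m\to\infty$, the average of the right-hand side over the roots of $\zeta^m=-1$ tends to its mean over the unit circle, which is
\[
1+\frac{2a}{\sqrt{1+4ab}}<1+\sqrt{a/b}<3.
\]
Thus $\tr G^{-1}\leq3m$ for large $n$. By Lemmas~\ref{lem:double} and~\ref{lem:surgery} and the additivity of $d$, we have $\delta_{\max}(\Dbl N_0)=m(a-2)/8$. It follows that
\[
\delta_{\max}\bigl(M_n(K(a,b;U))\bigr)\geq\frac{m(a-3)}8.
\]
By Lemma~\ref{lem:knots}(1), interchanging $a$ and $b$ reverses the orientation of the branched cover. Adding the inequalities for $(a,b)$ and $(b,a)$ therefore gives
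\begin{equation}\label{eq:lower}
\osc\bigl(M_n(K(a,b;U))\bigr)\geq\frac m{16}\bigl(2(a+b)-12\bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: an upper bound for $J=D_k$.}
Now include the $u_i$ with $i$ even among the initial surgeries. This collection is $\tau$-invariant because $m$ is even. Without the odd $u_i$, the closed chain falls apart into the linear chains
\[
\beta_{i-1},\ v_{i-1},\ u_i,\ v_i,\ \beta_i\qquad(i\text{ even}),
\]
with framings $-b,0,-1,0,-b$. These chains and the $\alpha_i$ lie in disjoint balls which miss the axis and are freely permuted by $\tau$. In each chain, slide $u_i$ over $\beta_{i-1}$ and $\beta_i$ to unlink it from $v_{i-1}$ and $v_i$, and then cancel the two pairs $v\cup\beta$. What remains is the knot $(-J)\#(-J)=-D_{2k}$ with framing $-(2b+1)$. The initial surgeries thus give $\Dbl N_1$, where
\[
N_1=\Bigl(\mathop{\#}^{m}S^3_{a-1}(D_k)\Bigr)\#\Bigl(\mathop{\#}^{m/2}-S^3_{2b+1}(D_{2k})\Bigr).
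\]
Since $a-1\geq4k$ and $2b+1\geq8k$, Lemmas~\ref{lem:double} and~\ref{lem:surgery} yield
\begin{equation}\label{eq:base}
\delta_{\min}(\Dbl N_1)\geq-\frac{5m}8-\frac m2\cdot\frac{b-3k}4=-\frac m{16}(2b-6k+10).
\end{equation}

Let $W_1\subset W_0$ be the cobordism from $\Dbl N_1$ to $M_n(K(a,b;D_k))$ formed by the remaining handles. There are $m$ pairs along the $e_i$ and $m/2$ pairs along the odd $u_i$, so $r=3m/2$. The handle classes of $W_1$ are the projections of the corresponding classes of $W_0$ to the orthogonal complement of the even $u_i$. This projection commutes with $\tau$ and does not increase the quantity $-h^2$ for any class $h$.

We can now bound the diagonal entries of the matrix $G$ for $W_1$. The entry belonging to $e_i$ is at most $a/(a-1)\leq2$. For odd $i$, the class $u_i$ has the same projection as
\[
h=u_i+\tfrac12(u_{i-1}+u_{i+1}).
\]
We have $-h^2=\frac32(2b+1)-2b=b+\frac32$, and $h\cdot\tau h=0$ since $m\geq4$. So the entry belonging to $u_i$ is at most $b+2$. Therefore
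\[
\frac{r-\tr G}8\geq\frac18\Bigl(\frac{3m}2-2m-\frac{m(b+2)}2\Bigr)=-\frac m{16}(b+3).
\]
Combining this with \eqref{eq:base} and Lemma~\ref{lem:handles}, we find
\[
\delta_{\min}\bigl(M_n(K(a,b;D_k))\bigr)\geq-\frac m{16}(3b-6k+13).
\]
Adding the inequalities for $(a,b)$ and $(b,a)$ as before gives
\begin{equation}\label{eq:upper}
\osc\bigl(M_n(K(a,b;D_k))\bigr)\leq\frac m{16}\bigl(3(a+b)-12k+26\bigr).
\end{equation}

The right-hand side of \eqref{eq:lower} exceeds that of \eqref{eq:upper} by
\[
\frac m{16}\bigl(12k-(a+b)-38\bigr)\geq\frac m{16}(2k-38)>0.\qedhere
\]
\end{proof}

\subsection{Construction of the summand}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the following two sets of triples $(a,b,k)$:
\[
\mathcal I_2=\{(5k,5k,k):k\geq20\},\qquad
\mathcal I_\infty=\{(5k,5k-2,k):k\geq20,\ k\equiv2\bmod3\}.
\]
All of them satisfy the hypotheses of Proposition~\ref{prop:osc}. On $\mathcal I_2$ we have $4ab+1=(10k)^2+1$, and on $\mathcal I_\infty$ we have $4ab+1=(10k-2)^2-3\equiv6\bmod9$. In neither case is $4ab+1$ a square. The products $ab$ are $(5k)^2$ and $(5k-1)^2-1$, respectively, so they are all distinct. Thus the modules $\Lambda/(\Delta_{ab})$ are simple and pairwise nonisomorphic.

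For $j=(a,b,k)\in\mathcal I_2\cup\mathcal I_\infty$, set
\[
E_j=K(a,b;U),\qquad E'_j=K(a,b;D_k),\qquad K_j=E_j\#-E_j',\qquad S_j=X(E_j).
\]
By Lemma~\ref{lem:knots}(3), the knot $K_j$ is topologically slice. Proposition~\ref{prop:osc} shows that $\osc(M_n(E_j))>0$ for large $n$, so $S_j$ is an atom. Together with \eqref{eq:osc}, it also shows that $X(E_j')\not\cong\pm S_j$. Theorems~\ref{thm:mult} and~\ref{thm:hom} now give
\begin{equation}\label{eq:dual}
\mu_{S_i}\bigl(\mathcal S[K_j]\bigr)=\mu_{S_i}(X(E_j))-\mu_{S_i}(X(E'_j))=
\begin{cases}1&\text{if }i=j,\\0&\text{if }i\neq j.\end{cases}
\end{equation}

We next determine the target groups. If $j\in\mathcal I_2$, then $2[K_j]=0$ in $\mathcal C$ by Lemma~\ref{lem:knots}(1), so \eqref{eq:dual} forces $\Gamma_{S_j}=\Z_2$. Let $j\in\mathcal I_\infty$. An isomorphism $S_j\cong-S_j$ would be multiplication by an element $\xi$ of the field $\Lambda/(\Delta_{ab})=\Q(\sqrt{4ab+1})$ with $\xi\bar\xi=-1$. The involution of this field is Galois conjugation, so we would obtain a nonzero integer solution of $x^2+z^2=(4ab+1)y^2$. This is impossible, since the left-hand side has even $3$-adic valuation and the right-hand side has odd $3$-adic valuation. Hence $\Gamma_{S_j}=\Z$.

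Put $\Gamma=\bigoplus_j\Gamma_{S_j}\cong\Z^\infty\oplus\Z_2^\infty$. Sending the $j$th generator to $[K_j]$ defines a homomorphism $\kappa\colon\Gamma\to\mathcal T$. An Alexander module has finitely many composition factors, so by Theorem~\ref{thm:mult}(2) only finitely many $\mu_{S_j}$ are nonzero on any given class. They therefore assemble into a homomorphism $\mu\colon\Omega(S^1\times S^2)\to\Gamma$. By \eqref{eq:dual}, the composite
\begin{equation}\label{eq:retract}
\Gamma\xrightarrow{\ \kappa\ }\mathcal T\subset\mathcal C\xrightarrow{\ \mathcal S\ }\Omega(S^1\times S^2)\xrightarrow{\ \mu\ }\Gamma
\end{equation}
is the identity. Consequently $\Omega(S^1\times S^2)=\mathcal S\kappa(\Gamma)\oplus\ker\mu$.

The map $\iota\circ\mathcal S$ factors through the topological concordance group, so $\mathcal S\kappa(\Gamma)\subset\ker\iota$. A homology handle with trivial Alexander polynomial has zero Alexander module, so it lies in $\ker\mu$.
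\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
If $H_*(\wt W;F)$ is finite-dimensional, then so is $H_*(\wt W;\Q)$ \cite[Lemma~2.16]{KPT26}. There is thus a natural homomorphism $\Omega_F(S^1\times S^2)\to\Omega(S^1\times S^2)$ whose composite with $\mathcal S_F$ is $\mathcal S$. By \eqref{eq:retract}, following this homomorphism by $\mu$ gives a left inverse of $\mathcal S_F\circ\kappa$, and this left inverse vanishes on handles with trivial Alexander polynomial. Zero-surgery on a topologically slice knot is topologically integral homology cobordant to $S^1\times S^2$, so it is trivial in $\Omega_F^{\mathrm{top}}(S^1\times S^2)$ \cite[Lemma~2.10]{KPT26}. Hence the summand $\mathcal S_F\kappa(\Gamma)$ lies in $\ker\iota_F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
By \eqref{eq:retract}, the map $\mu\circ\mathcal S\colon\mathcal C\to\Gamma$ is a left inverse of $\kappa$. Thus $\kappa(\Gamma)\cong\Z^\infty\oplus\Z_2^\infty$ is a direct summand of both $\mathcal C$ and $\mathcal T$.
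\end{proof}

\end{document}
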